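\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newcommand*{\A}{\mathbb{A}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\K}{\mathbb{K}}
\newcommand*{\cL}{\mathcal{L}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\bb}{\mathbf{b}}
\newcommand*{\PGL}{\mathrm{PGL}}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\norm}[1]{\lVert #1\rVert}
\newcommand*{\veps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\title{An asymmetric Elekes--Szab\'o theorem over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that one-dimensional algebraic groups are the only obstruction to the sum-product phenomenon in $\F_p$, even when the sets involved have very different sizes.

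If a surface is not group-like, $\abs{A}=\abs{C}\leq p^{1-\veps}$ and $\abs{B}\geq\abs{A}^{\veps}$, then the surface has $O(\abs{A}^{1-\delta}\abs{B})$ points on $A\times B\times C$, where $\delta>0$ depends only on $\veps$. The same holds with any number of small sets in place of $B$. Consequently, every rational function $g$ whose graph is not group-like satisfies $\abs{g(A,B)}\gg\abs{A}^{1+\delta}$. The case of equal sets gives a conjecture of Bukh and Tsimerman.
\end{abstract}

\section{Introduction and statement of the results}

\paragraph{Expanding polynomials.}
For a rational function $g$, let $g(A,B)$ be the set of its values at those points of $A\times B$ where it is defined. We write $X\ll Y$ for $X\leq CY$, and subscripts indicate what $C$ may depend on.

Elekes and R\'onyai \cite{ER} discovered that, over the reals, $g(A,A)$ is much larger than $A$ unless $g$ is a group law in disguise. Elekes and Szab\'o \cite{ES} extended this to complex surfaces: a surface has $O(n^{2-\delta})$ points on an $n\times n\times n$ grid unless it comes from a one-dimensional algebraic group. The exponent was lowered to $11/6$ by Raz, Sharir and de Zeeuw \cite{RSZ}, and to $12/7$ over the reals by Solymosi and Zahl \cite{SZ}. Bays and Zou \cite{BZ} proved that in characteristic zero a power saving survives when one of the three sets has only $n^{\veps}$ elements.

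Over $\F_p$, the first expanders in two variables, such as $x^2+xy$, were found by Bourgain \cite{Bo05}. Bukh and Tsimerman \cite{BT} proved that most polynomials expand sets of size greater than $p^{7/8}$, and conjectured that the Elekes--Szab\'o theorem holds in $\F_p$ for sets of all sizes, with an absolute exponent. Tao \cite{Tao} classified the polynomials that expand in the range $\abs{A}\abs{B}\gg p^{15/8}$. Recently Lewko \cite{Lewko} proved the Szemer\'edi--Trotter theorem over arbitrary fields, and Le Quang-Ham \cite{LQH} extended it to two-parameter families of curves; see also \cite{MW}.

Estimates for two-parameter families give no growth once $B$ is smaller than a fixed power of $A$. Yet this is the range that matters if $B$ is to be a set of seeds for a condenser, or of steps for a random walk. The results that we know in this range concern affine and M\"obius maps \cite{Bo12,Murphy}, and rest on growth in finite-dimensional groups. Here we treat all algebraic relations.

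\paragraph{Points on hypersurfaces.}
Let $\K$ be an algebraically closed field of characteristic $p>0$, and write $b=(b_1,\dotsc,b_k)$. Throughout, $f\in\K[x,y,b]$ is an irreducible polynomial of degree $d$ that involves $x$, $y$ and at least one $b_i$, and $V=\{f=0\}$. For $B=B_1\times\dotsb\times B_k$, let $N(f;A,C,B)$ be the number of zeros $(x,y,b)\in A\times C\times B$ of $f$ for which $f(\cdot,\cdot,b)$ is not the zero polynomial. When $k=1$ the last condition is automatic.

\begin{definition}
The hypersurface $V$ is \emph{group-like} if there are a connected one-dimensional algebraic group $G$ over $\K$ and non-constant points $P,Q,R\in G\bigl(\overline{\K(V)}\bigr)$, algebraic over $\K(x)$, $\K(y)$ and $\K(b)$ respectively, such that $P+Q+R=0$.
\end{definition}

For $k=1$ this is the definition in \cite{BT}, stated in terms of generic points. Our main result is the following.

\begin{theorem}\label{main}
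There is an absolute constant $C_0$ with the following property. Let $0<\veps\leq1$ and $\delta=\exp(-C_0/\veps)$. Suppose $V$ is not group-like. If $A,C,B_1,\dotsc,B_k\subset\K$ are finite sets with $\abs{A},\abs{C}\leq n$ and $\abs{B_i}\geq n^{\veps}$ for all $i$, then
\begin{equation*}
N(f;A,C,B)\ll_{d,k,\veps} n\abs{B}\bigl(n^{-\delta}+(n/p)^{\delta}\bigr).
\end{equation*}
\end{theorem}

The trivial bound is $dn\abs{B}$. The exponent $\delta$ depends neither on the degree nor on the number of variables. A term involving $n/p$ is needed because of $A=C=\F_p$.

The case $k=\veps=1$ is the conjecture of Bukh and Tsimerman. In that case a two-parameter incidence bound suffices, and the one in \cite{LQH} gives a good exponent.

\begin{theorem}\label{balanced}
If $k=1$, the surface $V$ is not group-like and $\abs{A},\abs{B},\abs{C}\leq n$, then
\begin{equation*}
N(f;A,C,B)\ll_d n^{11/6}+n^{5/2}p^{-1/2}.
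\end{equation*}
In particular, the conjecture at the end of \cite{BT} holds with $\delta=1/6$.
\end{theorem}

There is a differential test for the hypothesis. Suppose $p>d$. Then $(x,b)$ is a separating transcendence basis of $\K(V)$, with derivations $\partial_x,\partial_{b_1},\dotsc,\partial_{b_k}$. Put $v_i=f_{b_i}/f_x\in\K(V)$. Call $V$ \emph{flat} if there is $\lambda\in\K(V)$ such that
\begin{equation}\label{flat}
\partial_xv_i=\lambda v_i\quad\text{and}\quad\partial_{b_i}\lambda=0\qquad\text{for all }i.
\end{equation}
We prove both theorems also with ``not flat'' in place of ``not group-like''.

\paragraph{Sum-product estimates.}
In the next two results $\delta=\exp(-C_1/\veps)$ with $C_1$ absolute, all sets lie in $\F_p$, and $A$ is sufficiently large in terms of $d$ and $\veps$.

\begin{theorem}\label{expander}
Let $g\in\F_p(x,y)$ be a rational function of degree $d$ that depends on both variables. Suppose that its graph is not group-like, or that $\partial_x\partial_y\log(g_x/g_y)\neq0$. If $\abs{B}\geq\abs{A}^{\veps}$, then
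\begin{equation*}
\abs{g(A,B)}\gg_{d,\veps}\abs{A}\min\bigl(\abs{A},p/\abs{A}\bigr)^{\delta}.
\end{equation*}
\end{theorem}

\begin{theorem}\label{sumprod}
Let each of $*$ and $\circ$ be addition or multiplication, and let $g\in\F_p(x)$ be non-constant of degree $d$. If both operations are addition, assume $g\neq\alpha x+\beta$. If both are multiplication, assume $g\neq\alpha x^m$. If $\abs{B_1},\abs{B_2}\geq\abs{A}^{\veps}$, then
\begin{equation*}
\abs{A*B_1}+\abs{g(A)\circ B_2}\gg_{d,\veps}\abs{A}\min\bigl(\abs{A},p/\abs{A}\bigr)^{\delta}.
\end{equation*}
\end{theorem}

To prove Theorem~\ref{main} we view each $b$ as a correspondence between $A$ and $C$, and compose many of these, as in \cite{BZ}. If the theorem fails, the compositions are curves with nearly $n$ points on $A\times A$. We show by the polynomial method that there can be only slightly more than $n$ such curves, however many parameters their family has. On the other hand, each new factor adds a parameter to the family, unless the correspondences generate a finite-dimensional Lie algebra of vector fields. By Lie's classification, $V$ is then group-like or a family of M\"obius maps. In the latter case growth in groups supplies enough distinct compositions.

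Sections~\ref{sec_an} and~\ref{sec_alg} collect the tools. The bound on rich curves is proved in Section~\ref{sec_rich}, and the four theorems in Sections~\ref{sec_main} and~\ref{sec_sp}. Section~\ref{sec_tri} contains the proof of the algebraic classification, and Section~\ref{sec_rem} lists some open problems.

\section{Analytic tools}\label{sec_an}

\begin{lemma}[\cite{Lewko} for lines; \cite{LQH}, Theorem~1.2]\label{st}
Let $H\in\K[x,y,a_1,a_2]$ have degree at most $t$. Consider $m$ points of $\K^2$, and $l$ distinct irreducible curves, each a component of $\{H(\cdot,\cdot,a)=0\}$ for some $a$ with $H(\cdot,\cdot,a)\neq0$. The number of incidences between them is $\ll_t(ml)^{2/3}+m+l+ml/p$.
\end{lemma}

\begin{lemma}\label{walks}
Let $T$ be a bounded operator between $\ell^2$-spaces. If $\abs{A},\abs{C}\leq n$ and $\langle T1_A,1_C\rangle\geq\kappa n>0$, then $\langle(T^*T)^r1_A,1_A\rangle\geq\kappa^{2r}n$ for every $r\geq1$.
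\end{lemma}
\begin{proof}
By Cauchy--Schwarz, $\norm{T1_A}^2\geq\kappa^2n$. By the spectral theorem and Jensen's inequality, $\langle(T^*T)^r1_A,1_A\rangle\geq\norm{T1_A}^{2r}/\abs{A}^{r-1}$.
\end{proof}

An \emph{$L$-approximate group} is a finite symmetric set $S$ containing the identity such that $S^2$ is covered by $L$ left translates of $S$. The next lemma is the weighted Balog--Szemer\'edi--Gowers theorem, which originates in \cite{BG}.

\begin{lemma}[\cite{TaoBook}]\label{bsg}
Let $\nu$ be a symmetric, finitely supported probability measure on a group, with $\norm{\nu*\nu}_2\geq\norm{\nu}_2/L$, where $L\geq2$. Then there are an $L^{O(1)}$-approximate group $S$ and an element $g$ such that $\abs{S}\leq L^{O(1)}\norm{\nu}_2^{-2}$ and $\nu(gS)\geq L^{-O(1)}$.
\end{lemma}

We also use Helfgott's product theorem \cite{Helfgott}, in the form valid over every field.

\begin{lemma}[\cite{BGT}, Theorem~5.5]\label{bgt}
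Let $S\subset\PGL_2(\K)$ be an $L$-approximate group, $L\geq2$. Then $S$ lies in a proper algebraic subgroup of complexity $O(1)$, or $\abs{S}\leq L^{O(1)}$, or $S$ generates a group of order at most $L^{O(1)}\abs{S}$.
\end{lemma}

These give a flattening lemma of Bourgain--Gamburd type \cite{BG}. The treatment of the affine group below is a standard one; compare \cite{Murphy}.

\begin{lemma}\label{flatten}
Let $p>5$ and $2\leq M\leq p$, and let $G$ be $\PGL_2(\K)$ or one of its Borel subgroups. Let $\nu$ be a symmetric, finitely supported probability measure on $G$. Suppose that $\nu$ gives mass $O(1/M)$ to every coset of a proper algebraic subgroup of $G$ of complexity $O(1)$, and that $\norm{\nu}_2^{-2}\leq pM^{1/2}$. Then $\norm{\nu*\nu}_2\ll M^{-c}\norm{\nu}_2$, where $c>0$ is absolute.
\end{lemma}
\begin{proof}
Put $L=2\norm{\nu}_2/\norm{\nu*\nu}_2$, and write $X\lesssim Y$ for $X\ll L^{O(1)}Y$ with an absolute exponent. We must show that $M\lesssim1$. Lemma~\ref{bsg} gives $S$ and $g$ with $\abs{S}\lesssim pM^{1/2}$ and $\nu(gS)\gtrsim1$. We are done if $S$ is covered by $\lesssim1$ cosets of a proper subgroup of bounded complexity.

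Let $G=\PGL_2(\K)$. By Lemma~\ref{bgt} we may assume that $S$ generates a group of order $\lesssim pM^{1/2}$. By Dickson's classification, a finite subgroup of $G$ preserves a set of one or two points of $\mathbb{P}^1$, or has order at most $60$, or contains a conjugate of $\mathrm{PSL}_2(\F_p)$. In the first two cases we are done. In the last, $p^3\lesssim pM^{1/2}$, and so $M\lesssim1$.

Now let $G$ be the group of maps $x\mapsto\tau x+w$. If the elements of $S$ commute, then they are all translations or have a common fixed point in $\K$, and we are done. Otherwise the set $W=\{w:(x\mapsto x+w)\in S^4\}$ contains a non-zero element. Let $T$ be the set of slopes $\tau$ occurring in $S$. Since $S$ is covered by $\abs{T}$ cosets of the translation group, $\abs{T}\gtrsim M$. Translations by elements of $W+TW$ lie in $S^{10}$. Counting by slopes, we get
\begin{equation*}
\abs{T}\abs{W+TW}\leq\abs{S^{11}}\lesssim\abs{S}\leq\abs{T}\abs{W}.
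\end{equation*}
The $\abs{T}\abs{W}$ lines $y=\tau x+w$ with $\tau\in T$ and $w\in W$ each contain $\abs{W}$ points of $W\times(W+TW)$. By Lemma~\ref{st},
\begin{equation*}
\abs{T}\abs{W}^2\lesssim\abs{T}^{2/3}\abs{W}^2+\abs{T}\abs{W}+\abs{T}\abs{W}^3/p.
\end{equation*}
Hence $\abs{T}\lesssim1$, or $\abs{W}\lesssim1$, or $\abs{W}\gtrsim p$. The first case gives $M\lesssim1$. The second implies the first, because $\abs{T}\leq\abs{W+TW}\lesssim\abs{W}$. In the third, $pM\lesssim\abs{T}\abs{W}\lesssim\abs{S}\lesssim pM^{1/2}$.
\end{proof}

\section{Algebraic tools}\label{sec_alg}

A constructible set has \emph{bounded complexity} if it is defined by boundedly many polynomials of bounded degree in boundedly many variables. Components, closures and projections of such sets have bounded complexity, uniformly in the field. We use this, and B\'ezout's theorem, without comment.

\begin{lemma}\label{fibres}
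Let $Z\subset\A^r\times\A^l$ be a constructible set of bounded complexity and dimension at most $l$. Consider a Cartesian product in $\A^l$ whose factors have at least $M$ elements each. Then the fibre of $Z$ has $O(1)$ points over all but an $O(1/M)$ fraction of this product.
\end{lemma}
\begin{proof}
The finite fibres have bounded size. The infinite ones lie over a hypersurface of bounded degree, to which the Schwartz--Zippel lemma applies.
\end{proof}

\begin{lemma}[\cite{Chardin}]\label{hilbert}
Let $W\subset\A^s$ be an irreducible variety of dimension $w$ and degree $\Delta$. The restrictions to $W$ of polynomials of degree at most $E$ form a space of dimension at most $\Delta\binom{E+w}{w}$.
\end{lemma}

Let $V^\circ=\{f=0,\ f_xf_y\neq0\}$. A \emph{walk of length $\ell$} consists of $z_0,\dotsc,z_\ell\in\K$ and $\bb=(b^1,\dotsc,b^\ell)\in\K^{k\ell}$ such that
\begin{equation*}
(z_{j-1},z_j,b^j)\in V^\circ\ \text{ for odd }j,\qquad(z_j,z_{j-1},b^j)\in V^\circ\ \text{ for even }j.
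\end{equation*}
The walks form a smooth variety $\Omega_\ell$ on which $(z_0,\bb)$ are \'etale coordinates. In these coordinates, consider the $k\ell\times k\ell$ matrix
\begin{equation}\label{wronsk}
\left(\frac{\partial^{\,r}}{\partial z_0^r}\frac{\partial z_\ell}{\partial b_i^j}\right),\qquad\text{with rows }0\leq r<k\ell\text{ and columns }(i,j).
\end{equation}
The \emph{rank} of a component of $\Omega_\ell$ is the generic rank of this matrix on it. It is the number of parameters on which the function $z_0\mapsto z_\ell$ really depends.

\begin{lemma}\label{tri}
Suppose $p$ is sufficiently large in terms of $d,k,\ell$. Then at least one of the following holds.
\begin{itemize}
\item[(a)] $V$ is both flat and group-like.
\item[(b)] Every component of $\Omega_\ell$ has rank at least $\ell$.
\item[(c)] There are the following objects, all of complexity $O_{d,k,\ell}(1)$: irreducible polynomials $\alpha(x,X)$ and $\beta(y,Y)$, each involving both of its variables; an irreducible locally closed set $\cB\subset\A^k\times\PGL_2$ whose projection to $\A^k$ is dominant with finite fibres; and a dense open set $U\subset V$. For every $(x,y,b)\in U$ there exist $X,Y\in\K$ and $(b,m)\in\cB$ with
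\begin{equation*}
\alpha(x,X)=\beta(y,Y)=0,\qquad Y=m(X).
\end{equation*}
Moreover, the elements $m^{-1}m'$, where $(b,m),(b',m')\in\cB$, do not all commute.
\end{itemize}
If $\ell=2$, then (a) or (b) holds.
\end{lemma}

The proof is deferred to Section~\ref{sec_tri}.

\section{Rich curves}\label{sec_rich}

Let $H\in\K[x,y,a_1,\dotsc,a_s]$, and let $a\in\K^s$ be such that $H(\cdot,\cdot,a)\neq0$. An irreducible component $\Gamma$ of the curve $H(\cdot,\cdot,a)=0$ is \emph{non-degenerate} if the derivatives $H_{a_1}(\cdot,\cdot,a),\dotsc,H_{a_s}(\cdot,\cdot,a)$ are linearly independent as functions on $\Gamma$. A point $q\in\Gamma$ is \emph{regular} if $H_y(q,a)\neq0$.

\begin{lemma}\label{rich}
Let $\deg H\leq t$ and $0<\theta\leq1$. Let $P\subset\K^2$ have at most $n^2$ points, and let $\cL\subset\K^s$ be a finite set with $\abs{\cL}\geq Rn>0$. Suppose that for each $a\in\cL$ some non-degenerate component $\Gamma_a$ has at least $\theta n$ regular points in $P$. Then
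\begin{equation*}
\theta\ll_{s,t}\min(R,n,p/n)^{-c_s},\qquad\text{where }c_s=\tfrac12\cdot24^{-s}.
\end{equation*}
\end{lemma}

We follow Lewko \cite{Lewko} and Le Quang-Ham \cite{LQH} in using an auxiliary polynomial of large degree in $(x,y)$ and small degree in the parameters, and in differentiating it along the curves. With many parameters there is a new difficulty: the curves through a point $q$ may lie on a subvariety $W_q$ of the parameter space, and these subvarieties need bear no relation to one another. We let the auxiliary polynomial depend on only $\dim W_q$ linear forms in $a$. Comparing the tangent spaces of the various $W_q$ along one curve then shows that its $y$-derivative is again an auxiliary polynomial. The use of Wronskians in that comparison is as in \cite{GK}.

\begin{proof}
We may take $n$ to be an integer. Let $L$ be the least integer exceeding both $1/\theta$ and a large constant depending on $s,t$. Put $\Delta_s=L$ and $\Delta_{w-1}=\Delta_w^{24}$. It suffices to derive a contradiction from
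\begin{equation}\label{large}
\min(R,n,p/n)>\Delta_0^2.
\end{equation}
Implied constants in this proof depend on $s$ and $t$.

\textbf{Step 1: the varieties $W_q$.} For $q\in P$ let $\cL_q$ be the set of $a\in\cL$ for which $q$ is a regular point of $\Gamma_a$, and discard $q$ if $\cL_q$ is empty. We claim that there is an irreducible variety $W_q\subset\A^s$, of some dimension $w=w(q)$ and of degree at most $\Delta_w$, such that $S_q=\cL_q\cap W_q$ has at least $\abs{\cL_q}/\Delta_w$ elements and
\begin{equation}\label{dense}
\parbox{0.8\textwidth}{every polynomial of degree at most $\Delta_w^{21}$ that vanishes on at least a quarter of $S_q$ vanishes on $W_q$.}
\end{equation}
Indeed, start with $W_q=\A^s$. If a polynomial violates \eqref{dense}, its zero set meets $W_q$ in components of dimension $w-1$ and total degree at most $\Delta_w^{22}$. One of them contains at least $\abs{S_q}/(4\Delta_w^{22})\geq\abs{\cL_q}/\Delta_{w-1}$ points of $\cL_q$, and we pass to it. The process stops at $w=0$ at the latest.

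We have $\sum_q\abs{\cL_q}\geq\theta n\abs{\cL}$. The points with $w(q)=0$ contribute at most $n^2\Delta_0$, which by \eqref{large} is less than half of this. Hence there is $w\geq1$ such that, with $\Delta=\Delta_w$,
\begin{equation*}
\sum_{q:\,w(q)=w}\abs{S_q}\geq\frac{\theta n\abs{\cL}}{2s\Delta}\geq\frac{4n\abs{\cL}}{\Delta^3}.
\end{equation*}
Form a bipartite graph by joining each $q$ with $w(q)=w$ to the elements of $S_q$. Repeatedly delete any $q$ with fewer than $\abs{S_q}/4$ remaining neighbours, and any $a$ with fewer than $n/\Delta^3$. Deletions of each kind remove less than a quarter of the edges. So a non-empty graph remains, on vertex sets $P^*$ and $\cL^*$, and from now on neighbours are taken in this graph. By \eqref{dense}, $H(q,\cdot)$ vanishes on $W_q$ for each $q\in P^*$.

\textbf{Step 2: the auxiliary polynomial.} Fix $q_0\in P^*$, and a linear map $\pi\colon\A^s\to\A^w$ that is dominant on $W_{q_0}$. Put
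\begin{equation*}
J=\Delta^{20},\qquad D=n\Delta^{11}.
\end{equation*}
By \eqref{large}, we have $J<p$, $t(D+t)<p$ and $n>\Delta^4$. Let $\mathcal{F}$ be the space of polynomials of the form $F(x,y,a)=F_0(x,y,\pi(a))$, where $F_0$ has degree at most $D$ in $(x,y)$ and at most $J$ in the other $w$ variables. Call $F\in\mathcal{F}$ \emph{good} if $F(\cdot,\cdot,a)$ vanishes on $\Gamma_a$ for every $a\in\cL^*$.

The derivation $\mathcal{D}=H_y\partial_x-H_x\partial_y$ is tangent to each $\Gamma_a$. At a regular point $q$ the function $\tau=x-x(q)$ is a local parameter on $\Gamma_a$, and $\mathcal{D}$ acts as the unit $H_y$ times $d/d\tau$. For $j<J$ the degree of $\mathcal{D}^jF$ in $a$ is at most $(t+1)J\leq\Delta^{21}$. We claim that $F$ is good if and only if
\begin{equation}\label{contact}
(\mathcal{D}^jF)(q,\cdot)\text{ vanishes on }W_q\qquad\text{for all }q\in P^*\text{ and }0\leq j<J.
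\end{equation}
If $F$ is good, then $(\mathcal{D}^jF)(q,\cdot)$ vanishes at all neighbours of $q$, and \eqref{dense} gives \eqref{contact}. Conversely, assume \eqref{contact} and let $a\in\cL^*$. Since $J<p$, the restriction of $F(\cdot,\cdot,a)$ to $\Gamma_a$ vanishes to order at least $J$ at each neighbour of $a$. That makes at least $n\Delta^{17}>tD$ zeros, so the restriction is zero.

By Lemma~\ref{hilbert}, condition \eqref{contact} amounts to $O(n^2\cdot J\cdot\Delta J^w)=O(n^2\Delta^{21}J^w)$ linear equations, whereas $\dim\mathcal{F}\gg D^2J^w=n^2\Delta^{22}J^w$. So a non-zero good polynomial exists.

\textbf{Step 3: if $F$ is good, then so is $F_y$.} Fix $a\in\cL^*$. For $\xi\in\K^s$ let $\partial_\xi$ be differentiation with respect to the parameters in the direction $\xi$, and put
\begin{equation*}
U_\xi=(H_y\,\partial_\xi F-F_y\,\partial_\xi H)(\cdot,\cdot,a)\big|_{\Gamma_a}.
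\end{equation*}
This is linear in $\xi$, and is the restriction of a polynomial of degree at most $D+t$.

Let $q$ be a neighbour of $a$, and let $\xi$ lie in the Zariski tangent space $T_aW_q$. We show that $U_\xi$ vanishes to order at least $J$ at $q$. Work over $\K[\eta]/(\eta^2)$, and put $a'=a+\eta\xi$. Every polynomial that vanishes on $W_q$ vanishes at $a'$. In particular $H(q,a')=0$. As $H_y(q,a')$ is a unit, the equation $H(x(q)+\tau,y,a')=0$ has a power series solution $y=y_0(\tau)+\eta y_1(\tau)$ passing through $q$. Here $y_0$ parametrizes $\Gamma_a$, and $y_1=-\partial_\xi H/H_y$. By \eqref{contact}, $(\mathcal{D}^jF)(q,a')=0$ for $j<J$, and therefore
\begin{equation*}
F\bigl(x(q)+\tau,\ y_0(\tau)+\eta y_1(\tau),\ a'\bigr)\equiv0\pmod{\tau^J}.
\end{equation*}
The coefficient of $\eta$ on the left is $U_\xi/H_y$, which proves the assertion.

Let $\Xi=\{\xi:U_\xi=0\}$. We next show that $T_aW_q\subset\Xi$ for most neighbours $q$. We may assume that $\Xi\neq\K^s$. Let $u_1,\dotsc,u_\sigma$ be a basis of the space of all $U_\xi$, so that $1\leq\sigma\leq s$. The Wronskian $\mathcal{W}=\det(\mathcal{D}^{i-1}u_j)$ is the restriction to $\Gamma_a$ of a polynomial of degree $O(D)$. At a neighbour $q$, change the basis so that the orders of vanishing are $m_1<\dotsb<m_\sigma$. They are at most $t(D+t)<p$, so their Vandermonde determinant is non-zero in $\K$. Hence $\mathcal{W}$ has order exactly $\sum_j(m_j-j+1)$ at $q$. In particular $\mathcal{W}\neq0$. If $T_aW_q\not\subset\Xi$, then $m_\sigma\geq J$, and this order is at least $J-s$. That can happen for only $O(D/J)=O(n/\Delta^9)$ points $q$. As $a$ has at least $n/\Delta^3$ neighbours, more than $t^2$ of them satisfy $T_aW_q\subset\Xi$.

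Suppose that $\dim\Xi\leq w$. Since $\dim T_aW_q\geq w\geq1$, all of these tangent spaces are equal to $\Xi$, and we can pick a non-zero $\xi\in\Xi$. Because $H(q,\cdot)$ vanishes on $W_q$, the polynomial $\partial_\xi H(\cdot,\cdot,a)$ vanishes at more than $t^2$ points of $\Gamma_a$. So it vanishes on $\Gamma_a$, contrary to non-degeneracy.

Thus $\dim\Xi>w$, and there is a non-zero $\xi\in\Xi\cap\ker\pi$. For this $\xi$ we have $\partial_\xi F=0$, so $F_y\,\partial_\xi H=0$ on $\Gamma_a$. By non-degeneracy, $F_y=0$ on $\Gamma_a$, as claimed.

\textbf{Step 4: conclusion.} Take a non-zero good $F$ of least degree in $y$. By Step~3, $F_y=0$, and since $D<p$, the polynomial $F$ does not involve $y$. A curve with a regular point is not a vertical line, so $F(x,a)$ is the zero polynomial in $x$ for every $a\in\cL^*$. Thus every coefficient of $F$ as a polynomial in $x$ vanishes at the neighbours of $q_0$, and by \eqref{dense} on $W_{q_0}$. These coefficients are polynomials in $\pi(a)$, and $\pi(W_{q_0})$ is dense in $\A^w$. Hence $F=0$, a contradiction.
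\end{proof}

\section{Points on hypersurfaces}\label{sec_main}

\begin{proof}[Proof of Theorem~\ref{main}]
Implied constants may depend on $d,k,\veps$, except in exponents, where they are absolute. In view of the trivial bound, we may assume that $n$ and $p/n$ are large. Put $M=n^\veps$, and define $\kappa$ by $N(f;A,C,B)=\kappa n\abs{B}$. Let $\ell$ be the least even integer with $\ell\geq2/\veps$. We may assume that $\kappa^\ell M$ is larger than any given constant, since otherwise we are done.

Each $b\in B$ contributes at most $dn$ to $N(f;A,C,B)$. A proper closed subset of $V$ has dimension at most $k$. If it has bounded complexity, then by Lemma~\ref{fibres} it contributes $O(\abs{B}+n\abs{B}/M)$. So any dense open subset of $V$ of bounded complexity contains $\gg\kappa n\abs{B}$ points of $A\times C\times B$.

Apply Lemma~\ref{tri}. Alternative (a) is excluded, whether $V$ is assumed to be not group-like or not flat.

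\textbf{Case (b).} Apply Lemma~\ref{walks} to the matrix whose $(y,x)$ entry, for $x\in A$ and $y\in C$, is the proportion of $b\in B$ with $(x,y,b)\in V^\circ$. We obtain $\gg\kappa^\ell n\abs{B}^\ell$ walks of length $\ell$ with $z_0,z_\ell\in A$ and $\bb\in B^\ell$. A positive proportion of them lie on one component $Z$ of $\Omega_\ell$. Note that $z_0$ and $\bb$ determine a walk up to $O(1)$ choices.

The image of $Z$ under $(z_0,z_\ell,\bb)$ is dense in a hypersurface $H(x,y,\bb)=0$, where $H$ is irreducible, has bounded degree and involves $y$. As $p$ is large, $H_y$ does not vanish identically on $Z$. Choose an $\ell\times\ell$ minor of \eqref{wronsk} that is non-zero on $Z$. Write $\bb=(a,a')$, where $a=(a_1,\dotsc,a_\ell)$ are the parameters indexing its columns. Call a walk in $Z$ \emph{typical} if neither $H_y$ nor this minor vanishes at it.

The endpoints $(z_0,z_\ell)$ of a typical walk form a regular point of a unique component $\Gamma$ of $H(\cdot,\cdot,\bb)=0$. This component is non-degenerate with respect to $a$. Indeed, $\partial z_\ell/\partial a_i=-H_{a_i}/H_y$ on $Z$, so a linear relation among the $H_{a_i}$ on $\Gamma$ would give one among the columns of the minor.

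By Lemma~\ref{fibres}, only $O(n\abs{B}^\ell/M)$ of our walks are not typical, which is negligible. Each $\bb$ carries $O(n)$ walks, so a fraction $\gg\kappa^\ell$ of all $\bb\in B^\ell$ carry $\gg\kappa^\ell n$ typical ones. By averaging we can fix $a'$ so that this happens for $\gg\kappa^\ell M^\ell\geq\kappa^\ell n^2$ values of $a$. For each of them, some non-degenerate component has $\gg\kappa^\ell n$ regular points in $A\times A$. Lemma~\ref{rich} with $s=\ell$ gives
\begin{equation*}
\kappa^\ell\ll\min(\kappa^\ell n,\ n,\ p/n)^{-c_\ell}.
\end{equation*}
Hence $\kappa\ll n^{-\delta}+(n/p)^\delta$ with $\delta=c_\ell/(2\ell)=\exp(-O(1/\veps))$.

\textbf{Case (c).} Put
\begin{gather*}
\tilde A=\{X:\alpha(x,X)=0\text{ for some }x\in A\},\qquad
\tilde C=\{Y:\beta(y,Y)=0\text{ for some }y\in C\},\\
\tilde B=\{(b,m)\in\cB:b\in B\}.
\end{gather*}
Then $\abs{\tilde A},\abs{\tilde C}\ll n$, and $\abs{B}\ll\abs{\tilde B}\ll\abs{B}$ by the Schwartz--Zippel lemma. Let $T$ be the average, over $(b,m)\in\tilde B$, of the unitary operators by which $m$ acts on $\ell^2(\mathbb{P}^1(\K))$. Every point of $U\cap(A\times C\times B)$ yields a solution of $Y=m(X)$ in $\tilde A\times\tilde C\times\tilde B$, and each solution arises $O(1)$ times. So $\langle T1_{\tilde A},1_{\tilde C}\rangle\gg\kappa n$. Let $\mu$ be the distribution of $m^{-1}m'$ for two independent uniform elements of $\tilde B$. It is symmetric, and by Lemma~\ref{walks}
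\begin{equation}\label{moebrich}
\sum_g\mu^{*r}(g)\,\abs{\tilde A\cap g\tilde A}\gg_r\kappa^{2r}n.
\end{equation}

The set $S=\{m^{-1}m':(b,m),(b',m')\in\cB\}$ is irreducible and symmetric, and contains the identity. The closures of $S,S^2,\dotsc$ increase in dimension until they reach a connected group $G$, so $S^3$ is dense in $G$. Since $G$ is not abelian, it is $\PGL_2(\K)$ or a Borel subgroup. Consider a coset of a proper algebraic subgroup of $G$ of bounded complexity. Its preimage under the dominant map $\cB^6\to G$ is a proper closed subset, and so projects into a hypersurface of bounded degree in $\A^{6k}$. By the Schwartz--Zippel lemma, $\mu^{*3}$ gives the coset mass $O(1/M)$. The same is then true of $\mu^{*r}$ for every $r\geq3$.

Put $\nu_0=\mu^{*3}$ and $\nu_{j+1}=\nu_j*\nu_j$. As long as $\norm{\nu_j}_2^{-2}\leq nM^{1/2}$, Lemma~\ref{flatten} shows that each step multiplies $\norm{\nu_j}_2^{-2}$ by at least $M^c$. So $\norm{\nu_j}_2^{-2}>nM^{1/2}$ for some $j\leq1+2/(c\veps)$. With $r=6\cdot2^j$ we get
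\begin{equation*}
\norm{\mu^{*r}}_\infty\leq\norm{\nu_j}_2^2<n^{-1}M^{-1/2}.
\end{equation*}
By \eqref{moebrich}, there are therefore $\gg\kappa^{2r}M^{1/2}n$ distinct M\"obius maps whose graphs have $\gg\kappa^{2r}n$ points in $\tilde A\times\tilde A$.

After a translation of the $x$-axis, none of these maps has a pole at $0$. Their graphs then belong to the family
\begin{equation*}
H=y(a_1x+1)-a_2x-a_3,
\end{equation*}
and all their affine points are regular. They are non-degenerate, since a linear relation among $xy$, $x$ and $1$ would force the map to be constant or to have a pole at $0$. Lemma~\ref{rich} with $s=3$ gives
\begin{equation*}
\kappa^{2r}\ll\min(\kappa^{2r}M^{1/2},\ n,\ p/n)^{-c_3}.
\end{equation*}
Hence $\kappa\ll n^{-\delta}+(n/p)^\delta$ with $\delta=c_3\veps/(8r)=\exp(-O(1/\veps))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{balanced}]
Enlarge $B$ to have $n$ elements, and argue as in case (b) with $\ell=2$ and $M=n$. This is permitted by the last sentence of Lemma~\ref{tri}. We obtain $\gg\kappa^2n^3$ typical walks. Each gives an incidence between a point of $A\times A$ and a non-degenerate component $\Gamma$ of $H(\cdot,\cdot,a)=0$, where $a\in B^2$.

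A fixed curve $\Gamma$ is a non-degenerate component for only $O(1)$ values of $a$. Indeed, such an $a$ solves the equations $H(q,a)=0$ for all $q\in\Gamma$. These have bounded degree, and non-degeneracy says that their gradients span $\K^2$, so $a$ is an isolated solution. Lemma~\ref{st} now gives $\kappa^2n^3\ll n^{8/3}+n^4/p$, which is the stated bound on $\kappa n^2$.

The conjecture in \cite{BT} also allows $f$ to be irreducible over $\F_p$ but not over $\overline{\F}_p$. Then its zeros in $\F_p^3$ lie on the intersection of two conjugate surfaces, and there are $O_d(n)$ of them on the grid.
\end{proof}

\section{Sum-product estimates}\label{sec_sp}

In both proofs we may assume that the quantity $n$ to be bounded is at most $\abs{A}^2$, so that Theorem~\ref{main} applies with $\veps/2$ in place of $\veps$. It will give $\abs{A}\ll n\bigl(n^{-\delta}+(n/p)^\delta\bigr)$, and hence $n\gg\abs{A}\min(\abs{A},p/\abs{A})^{\delta/2}$.

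\begin{proof}[Proof of Theorem~\ref{expander}]
Let $V$ be the closure of the graph $y=g(x,b)$. Put $C=g(A,B)$ and $n=\max(\abs{A},\abs{C})$. Note that $n\ll_d\abs{C}$, since $g(\cdot,b)$ is non-constant for some $b\in B$. The function $g$ is undefined at $O_d(\abs{A}+\abs{B})$ points of $A\times B$, so $N(f;A,C,B)\gg\abs{A}\abs{B}$. Here $v_1=g_b/g_x$, so \eqref{flat} says precisely that $\partial_x\partial_b\log(g_x/g_b)=0$. Thus Theorem~\ref{main} applies under either hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sumprod}]
Remove $0$ from $B_1$ and $B_2$. Let $V$ be the hypersurface parametrized by $x=u*b_1$ and $y=g(u)\circ b_2$, and let $n$ be the larger of $\abs{A*B_1}$ and $\abs{g(A)\circ B_2}$. Taking $u\in A$ shows that
\begin{equation*}
N(f;A*B_1,\ g(A)\circ B_2,\ B_1\times B_2)\gg\abs{A}\abs{B_1}\abs{B_2}.
\end{equation*}
It remains to check that $V$ is not flat. Put $e_+(u)=1$, $e_\times(u)=u$ and $\rho(u)=e_*(u)g'(u)/e_\circ(g(u))$. Differentiating the parametrization gives
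\begin{equation*}
v_1=-\frac{e_*(x)}{e_*(b_1)},\qquad v_2=\frac{e_*(x)}{\rho(u)\,e_\circ(b_2)}.
\end{equation*}
If $V$ is flat, then $\partial_x(v_1/v_2)=0$. As $p$ is large, $\rho$ is then constant. According to the operations, $\rho$ is one of $g'$, $ug'/g$, $ug'$ and $g'/g$. In the first case $g$ is affine. In the other three, comparing residues shows that $g$ is a monomial, a constant and a constant, respectively. All of these are excluded.
\end{proof}

\section{Proof of Lemma~\ref{tri}}\label{sec_tri}

We use two classical theorems.

\begin{lemma}[Lie; see \cite{Olver}, Chapter~2]\label{lie}
Let $\mathfrak{l}$ be a finite-dimensional Lie algebra of holomorphic vector fields on a disc in $\C$, not all vanishing at the centre. Then there is a local coordinate $X$ at the centre in which $\mathfrak{l}$ lies in the span of $\partial_X$, $X\partial_X$ and $X^2\partial_X$.
\end{lemma}

\begin{lemma}[Weierstrass; see \cite{Phragmen}]\label{weier}
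Let $\phi$ be a non-constant holomorphic germ at $0$ such that $\phi(u)$, $\phi(v)$ and $\phi(u+v)$ are algebraically dependent. Then $\phi$ is algebraic over $\C(u)$, over $\C(e^{cu})$ for some $c\neq0$, or over $\C(\wp(u))$ for some Weierstrass function $\wp$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{tri}]
\textbf{Reduction to $\C$.} For fixed $d,k,\ell$, irreducibility, flatness and (b) are first-order conditions on the coefficients of $f$. So are (c) and being group-like, once a bound is fixed on the complexity of the witnesses. (A witness to being group-like consists of $G$ and the locus of $(x,y,b,P,Q,R)$.) Suppose that the lemma fails. Then for every $i$ there is a polynomial in characteristic greater than $i$ for which no alternative holds with witnesses of complexity at most $i$. An ultraproduct of these is a polynomial in characteristic zero for which no alternative holds at all. By the Lefschetz principle there is such a polynomial over $\C$. The same applies to the assertion about $\ell=2$. So it suffices to prove the lemma over $\C$, with no bounds on complexity.

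Near a general point $(x_0,y_0,b_0)$, the hypersurface $V$ is the graph $y=g_b(x)$ of a family of biholomorphic maps, and $v_i=\partial_{b_i}g_b/g_b'$. When $y$ is held fixed,
\begin{equation}\label{ode}
\partial x/\partial b_i=-v_i(x,b).
\end{equation}

\textbf{Flat hypersurfaces are group-like.} Condition \eqref{flat} says that the functions $v_i(\cdot,b)$ are all multiples of one function, that is, $v_i(x,b)=\mu_i(b)/X'(x)$ for some local coordinate $X$. By \eqref{ode}, this is equivalent to $V$ being given locally by an equation
\begin{equation}\label{additive}
X(x)+Y(y)+\Lambda(b)=0
\end{equation}
with $X',Y'\neq0$. In particular, flatness is symmetric in $x$ and $y$. Normalize $X$, $Y$ and $\Lambda$ to vanish at the base point. We may assume that $\partial\Lambda/\partial b_1\neq0$ there. Freeze $b_2,\dotsc,b_k$, and let $\phi,\psi,\chi$ be the local inverses of $X,Y,\Lambda$. Then
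\begin{equation*}
f\bigl(\phi(u),\psi(-u-v),\chi(v)\bigr)=0,
\end{equation*}
and all three partial derivatives of this polynomial are non-zero at the base point. Setting $v=0$, and then $u=0$, shows that each of $\phi(u)$, $\psi(-u)$ and $\chi(u)$ is algebraic over each of the others. Hence $\phi(u+v)$ is algebraic over $\C(\phi(u),\phi(v))$.

By Lemma~\ref{weier}, there are a connected one-dimensional group $G$ and a covering homomorphism $E\colon\C\to G(\C)$ such that $E(u)$ is algebraic over $\C(\phi(u))$, and hence also over $\C(\psi(u))$. Unfreeze the parameters, and put $P=E(X(x))$, $Q=E(Y(y))$ and $R=E(\Lambda(b))$. These points sum to zero, and $P$ and $Q$ are algebraic over $\C(x)$ and $\C(y)$. Finally $R(b)=-Q(g_b(x_0))$ is algebraic over $\C(b)$. So $V$ is group-like.

\textbf{Failure of (b) produces a Lie algebra.} Suppose that a component of $\Omega_\ell$ has rank less than $\ell$. Near a general point of it, write $z_j=h_j(z_0,\bb)$. The derivatives of $h_j$ with respect to the parameters, composed with the inverse of $h_j(\cdot,\bb)$, are vector fields on a disc in the $z_j$-line. Let $T_j(\bb)$ be their span, which depends only on $b^1,\dotsc,b^j$. Its dimension $\rho_j$ is constant near our point. We have $\rho_0=0$, and $\rho_\ell<\ell$ by the Wronskian criterion for linear dependence.

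For odd $j$ we have $h_j=g_b\circ h_{j-1}$ with $b=b^j$. By the chain rule, the pullback of $T_j(\bb)$ under $g_b$ is
\begin{equation*}
T_{j-1}(\bb)+\operatorname{span}\{v_1(\cdot,b),\dotsc,v_k(\cdot,b)\}.
\end{equation*}
The same holds for even $j$ with $x$ and $y$ exchanged. So the $\rho_j$ are non-decreasing, and $\rho_j=\rho_{j-1}$ for some $j$. Alternatives (a) and (c) are symmetric in $x$ and $y$, so we may use the notation of odd $j$. Since $b$ varies independently of $b^1,\dotsc,b^{j-1}$, all the fields $v_i(\cdot,b)$ lie in
\begin{equation*}
\mathfrak{l}=\bigcap_{\bb}T_{j-1}(\bb),
\end{equation*}
where $\bb$ ranges over a small polydisc.

The space $\mathfrak{l}$ is a Lie algebra. To see this, write $h=h_{j-1}$ and let $v,w\in\mathfrak{l}$. As $\rho_{j-1}$ is constant, there are holomorphic vector fields $\xi,\zeta$ on the parameter space with $\xi h=v\circ h$ and $\zeta h=w\circ h$. Then $[\xi,\zeta]h=(vw'-wv')\circ h$, so $[v,w]\in T_{j-1}(\bb)$ for every $\bb$.

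If the fields $v_i(\cdot,b)$ span a one-dimensional space, then $V$ is flat, and (a) holds. This is always so when $\ell=2$, for then $\dim\mathfrak{l}\leq\rho_2\leq1$.

\textbf{The remaining case.} Suppose that two of the fields $v_i(\cdot,b)$ are linearly independent. Let $X=X(x)$ be the coordinate given by Lemma~\ref{lie}. The ratio of the two fields is an algebraic function of $x$, and also a non-constant rational function of $X$. So $X$ is algebraic over $\C(x)$, and $Y(y)=X(g_{b_0}^{-1}(y))$ is algebraic over $\C(y)$.

In the coordinate $X$, the system \eqref{ode} is a Riccati equation along every path in the $b$-space, so its flow consists of M\"obius maps. Therefore
\begin{equation*}
Y(g_b(x))=m_b(X(x)),
\end{equation*}
where $m_b\in\PGL_2(\C)$ is holomorphic in $b$ and $m_{b_0}=1$. Evaluating at three values of $x$ shows that $m_b$ is an algebraic function of $b$. The logarithmic derivatives of $m_b$ are the fields $v_i(\cdot,b)$. If the $m_b$ commuted, these fields would lie in an abelian subalgebra of $\mathfrak{sl}_2$, which has dimension at most one. So they do not all commute.

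Let $\alpha$ and $\beta$ be the minimal polynomials of $X$ and $Y$. Let $\cB$ be a dense open subset of the Zariski closure of $\{(b,m_b)\}$ on which the projection to $\A^k$ has finite fibres. The Zariski closure of $\{(x,g_b(x),b,X(x),Y(g_b(x)),m_b)\}$ is irreducible and dominates $V$. The image of its part lying over $\cB$ contains a dense open set $U\subset V$. This proves (c).
\end{proof}

\section{Problems and remarks}\label{sec_rem}
\begin{itemize}
\item A single value of $b$ can contribute $n$ solutions, so the exponent in Theorem~\ref{main} cannot exceed $\veps$. Our exponent is exponentially small in $1/\veps$, because of Step~1 in Lemma~\ref{rich} and the repeated use of Lemma~\ref{flatten}. We expect that a power of $\veps$ is admissible.

\item Theorem~\ref{main} gives a saving until $n$ is a small constant multiple of $p$, but it is not an asymptotic formula. We do not know whether, for a generic polynomial $g$ of fixed large degree, $g(A,B)$ must cover almost all of $\F_p$ when $\abs{A}\geq p/100$ and $\abs{B}\geq p^\veps$.

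\item The bound of $n^{12/7}$ in \cite{SZ} uses the ordering of the real numbers. It would be interesting to obtain it in place of $n^{11/6}$ in Theorem~\ref{balanced}.
\end{itemize}

\end{document}
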